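\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Density \& code in irrational polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every irrational right triangle, isosceles triangle or parallelogram, each billiard orbit either has finitely many directions or is dense in the three-dimensional phase space. The same holds in all $k$-gons whose angles lie in a certain dense $G_\delta$ set. It follows that in these tables the code of any one non-exceptional orbit determines the polygon up to similarity.
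\end{abstract}

\maketitle

\section{Introduction}
Take one billiard orbit in a polygon $P$ and write down the sides it hits. {\em Does this sequence determine $P$?} Bobok and Troubetzkoy \cite{BT1,BT2} studied the question for rational polygons and non-exceptional orbits, that is, orbits which are not parallel to a generalized diagonal. They recovered the angles of $P$, and under unique ergodicity also its shape. Their starting point is the theorem of Zemlyakov and Katok \cite{ZK} that {\em every} non-exceptional orbit of a rational polygon is dense in its invariant surface. An irrational polygon has no such surfaces, so one must first ask: {\em what is the closure of an individual orbit?} We answer both questions for two large classes of irrational polygons.

Call a polygon quasi-minimal if every orbit with infinitely many directions is dense in the whole phase space $P\times S^1$. We first show that every irrational right triangle, isosceles triangle, parallelogram, right trapezoid and isosceles trapezoid is quasi-minimal. So is every irrational polygon in which all but two angles are multiples of $\pi/2$ (Theorem \ref{t-bipolar}, Corollary \ref{c-examples}). No arithmetic condition is needed. Next we find, for each $k$, a dense $G_\delta$ set of angles such that all $k$-gons with these angles are quasi-minimal, whatever their side lengths (Theorem \ref{t-typical}). In all these tables an orbit closure is a periodic orbit, a flat strip or the whole phase space, and outside a countable set of directions every orbit is dense (Corollary \ref{c-closures}). Finally we show that in these tables the code of any orbit with infinitely many directions determines the polygon up to similarity, among all $k$-gons (Theorem \ref{t-code}). In particular code equivalence with a non-exceptional leader implies order equivalence (Corollary \ref{c-order}). This is the irrational case, for these tables, of a question raised in \cite{BT2}.

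Earlier density results for irrational polygons concern typical orbits. A generic polygon is topologically transitive \cite{ZK} and ergodic \cite{KMS}, and the recent preprints \cite{O1,O2} prove ergodicity and weak mixing for every irrational triangle. These theorems leave out a meager or null set of orbits, about which they say nothing, and we do not use them. Orbits with finitely many directions do have to be set aside. Galperin \cite{Ga} gave non-periodic non-dense orbits in convex polygons. His triangular example was refuted by Tokarsky \cite{To}, but Slipantschuk, Bandtlow and Just \cite{SBJ} found such orbits in irrational isosceles triangles. Hence all three types of orbit closure occur in our class. On the side of coding, Duchin, Erlandsson, Leininger and Sadanand \cite{DELS} proved that the set of {\em all} codes determines a polygon, up to similarity or, for right-angled tables, an affine map; see also \cite{CCDLO}.

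The proof of Theorem \ref{t-bipolar} takes place in the infinite cyclic cover which is familiar from the study of periodic orbits in right triangles \cite{CHK,Tr}. We build there a barrier which an orbit must cross in order to keep acquiring new directions, and which can be crossed only through a prescribed small gate. The barrier is made of two orbits issued from corners. These are supplied by an auxiliary capacity estimate in Section \ref{s-flat}. Its starting point is the Fourier analysis of the horizontal Cauchy--Riemann operators, which goes back to Guillemin and Kazhdan \cite{GK} and was developed for flat surfaces by Forni \cite{F} and by Forni and Moll \cite{FM}. Theorem \ref{t-typical} refines the approximation method of \cite{ZK}. Section \ref{s-coding} is auxiliary as well, and adapts the non-crossing argument of \cite{BT1,BT2}.

We do not know whether every irrational triangle is quasi-minimal, and we do not treat the coding problem for orbits with finitely many directions.

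\section{Polygonal Billiards}\label{s-pb}

As in \cite{BT2}, polygons are compact and simply connected, they need not be convex, and no angle equals $\pi$. A $k$-gon $P$ has corners $p_1,\dots,p_k$, numbered counterclockwise, angles $\alpha_i$ at $p_i$, and sides $e_i=[p_i,p_{i+1}]$. Its interior is $P^\circ$. It is irrational if some $\alpha_i\notin\pi\bbq$. The billiard flow acts on $P\times S^1$, and a trajectory stops when it hits a corner. By an {\em orbit} we mean an infinite forward trajectory. Its {\em code} is the sequence of indices of the sides it hits. The number of reflections per unit time is bounded, locally uniformly in $P$.

Let $r_i$ be the linear reflection parallel to $e_i$, and let $D$ be the group generated by $r_1,\dots,r_k$. A generalized diagonal is a trajectory from a corner to a corner. A direction is {\em exceptional} if its $D$-orbit contains the direction of a side or of a link of a generalized diagonal. There are countably many exceptional directions. They include the directions of periodic orbits, since a maximal band of periodic orbits is bounded by generalized diagonals or sides. An orbit is non-exceptional if its initial direction is. A {\em flat strip} is an invariant set with finitely many directions, bounded by finitely many generalized diagonals, in which every orbit is dense.

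We will use three known results.

\begin{theorem}\cite{ZK,MT}\label{t-zk}
If $P$ is rational and $\theta$ is non-exceptional, then every orbit with direction in $D\theta$ is dense in $P\times D\theta$.
\end{theorem}

\begin{theorem}\cite[Theorem 4.1]{BT1}\label{t-bt}
Let $P$ be irrational. A non-exceptional orbit has infinitely many directions. The closure of a non-periodic orbit with finitely many directions is a flat strip.
\end{theorem}

\begin{theorem}\cite{GKT}\label{t-gkt}
An orbit with a periodic code is periodic. Two orbits with the same non-periodic code coincide from their first reflection on.
\end{theorem}

\begin{definition}
An irrational polygon $P$ is {\em quasi-minimal} if every orbit with infinitely many directions is dense in $P\times S^1$.
\end{definition}

\section{Flat Surfaces - Preparatory Results}\label{s-flat}

Let $S$ be a closed connected oriented flat surface with a finite set $\Sigma$ of cone points. Their angles are denoted by $\vartheta_p$, and the value $2\pi$ is allowed. Throughout the section we assume that some $\vartheta_p\notin\pi\bbq$. Put $\Theta=\sum_p\vartheta_p$.

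Let $M$ be the unit tangent bundle of $S\setminus\Sigma$. Locally it is the product of the plane and the circle. We give it the product metric and the measure $\di m=\di A\,\di\omega/2\pi$, where $\omega$ is the fibre coordinate. Parallel transport foliates $M$ by flat surfaces, which we call leaves. Each leaf has local coordinates $z$, unique up to translation, in which $\omega$ is the positive real direction. Thus the gradient $\nabla$ along the leaves, the operators $\partial=\partial/\partial z$ and $\bar\partial$, and the vector fields
$$X_\theta=e^{i\theta}\partial+e^{-i\theta}\bar\partial,\qquad Y_\theta=X_{\theta+\pi/2}$$
are defined on all of $M$. These fields commute and preserve $m$. The field $X_0$ generates the geodesic flow, and the rotation $R_\theta$ of the fibres carries $X_\theta$ to $X_0$.

A {\em separatrix} is a maximal geodesic issued from a point $p\in\Sigma$, viewed as a curve in $M$. Separatrices are parametrized by their initial angle $\varphi\in\bbr/\vartheta_p\bbz$, and we measure them by $\di\varphi$. Their total measure is $\Theta$. We will show that almost all of them are dense. The proof compares two estimates for a capacity, and it is essential that their constants agree.

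\begin{lemma}\label{l-energy}
Let $F_\theta\colon M\to[0,1]$ be Borel in $(\theta,w)$, with $F_{\theta+\pi}=F_\theta$. Assume that the $F_\theta$ are uniformly Lipschitz along the leaves and equal to $1$ over a fixed neighborhood of $\Sigma$. Let $\bar F$ be their average over $\theta$. Then
$$\int_M|\nabla\bar F|^2\,\di m\le 2\int_M\|X_\theta F_\theta\|\,\|Y_\theta F_\theta\|\,\di m,$$
where at each point of $M$ the norms are taken in $L^2(\di\theta/2\pi)$.
\end{lemma}

\begin{proof}
Write $F_\theta=\sum_nf_ne^{2in\theta}$ and $a_n=\partial f_n$. Then $|\nabla\bar F|^2=4|a_0|^2$, and $\bar\partial f_n=\overline{a_{-n}}$ because $F_\theta$ is real. For $n\ne0$ the function $f_n$ has compact support in $M$. Smoothing along the leaves and integrating by parts twice gives $\int|\partial f_n|^2=\int|\bar\partial f_n|^2$, that is,
\begin{equation}\label{e-stokes}
\int_M|a_n|^2\,\di m=\int_M|a_{-n}|^2\,\di m .
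\end{equation}
Let $x_j,y_j$ be the Fourier coefficients in $\theta$ of the real functions $X_\theta F_\theta$ and $Y_\theta F_\theta$. Since $X_\theta-iY_\theta=2e^{i\theta}\partial$, for $n\ge0$ and $j=2n+1$ we have $2a_n=x_j-iy_j$ and $2a_{-n-1}=\overline{x_j+iy_j}$. Hence
$$4|a_n|^2-4|a_{-n-1}|^2\le4|x_j||y_j|.$$
By the Cauchy--Schwarz inequality, the sum of the right hand sides over $n\ge0$ is at most $2\|X_\theta F_\theta\|\,\|Y_\theta F_\theta\|$. By (\ref{e-stokes}), the sum of the left hand sides has the same integral as $4|a_0|^2$.
\end{proof}

Fix a small Euclidean ball $U\subset M$ with center $w_0$, radius $\rho<1$ and compact closure. Put
$$\ell(w)=\max\{0,\rho-\dist(w,w_0)\},\qquad\lambda=\ell^2 .$$
Let $N(\theta)$ be the measure of the set of separatrices which meet $R_\theta U$.

For each $\theta$ use on the leaves the coordinates $(t,y)$ along $X_\theta,Y_\theta$, and assign to a path in a leaf the length $\int\sqrt{\lambda^2\di t^2+\di y^2}$. Thus moving along $X_\theta$ costs nothing outside $U$. Let $d_\theta(w)$ be the infimum of the lengths of the paths in a leaf which start at $w$ and whose foot point ends in $\Sigma$. This function is upper semicontinuous in $(\theta,w)$, and $d_{\theta+\pi}=d_\theta$. It is $1$-Lipschitz along the leaves and is at most the distance from the foot point of $w$ to $\Sigma$. Almost everywhere,
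\begin{equation}\label{e-eikonal}
X_\theta d_\theta=0\ \text{ if }\lambda=0,\qquad \lambda^{-2}(X_\theta d_\theta)^2+(Y_\theta d_\theta)^2\le1\ \text{ if }\lambda>0.
\end{equation}

\begin{lemma}\label{l-volume}
There is a constant $C$ such that for all $\theta$ and $0<r\le1$,
$$V_\theta(r):=\int_{\{d_\theta<r\}}\lambda\,\di m\le\frac{N(\theta)+N(\theta+\pi)}4\,r^2+Cr^{9/4}.$$
\end{lemma}

\begin{proof}
We may assume that $r$ is small. The set $\{0<\ell<r^{3/4}\}$ has measure $O(r^{3/4})$, so it contributes $O(r^{9/4})$.

Let now $\ell(w)\ge r^{3/4}$, and let $c$ be a path of length less than $r$ from $w$ to $\Sigma$. Put $a=\int_c\lambda|\di t|$. By Minkowski's inequality there is $b>\int_c|\di y|$ with $a^2+b^2<r^2$. Place $w$ at $(0,0)$, and let $(t_-,t_+)\times(-b,b)$ be the maximal rectangle of width $2b$ around $w$ which is isometrically immersed in the leaf. If $t_\pm$ is finite, there is a cone point on $\{t_\pm\}\times(-b,b)$. The path $c$ cannot leave the rectangle through $|y|=b$, and it ends in $\Sigma$. So it reaches one of the two ends.

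From a cone point on this end, an orbit $\sigma$ of $X_\theta$ or of $-X_\theta$ runs through the rectangle. The point $w$ is obtained from some $\sigma(s)$ by a displacement $y$ along $Y_\theta$, with $|y|<b$. The path $c$ passes over all the $t$-coordinates of $\sigma[0,s]$, within distance $2r$ of $\sigma$. As $\ell$ is $1$-Lipschitz,
$$h_\sigma(s):=\int_0^s\max\{0,\ell(\sigma(s'))-2r\}^2\,\di s'\le a .$$
Moreover $\ell(\sigma(s))-2r\ge\ell(w)-3r\ge(1-3r^{1/4})\ell(w)$. Hence $\sigma$ meets $U$, and
$$y^2+h_\sigma(s)^2<r^2,\qquad\lambda(w)\le(1-3r^{1/4})^{-2}h_\sigma'(s).$$

The curve $R_\theta\sigma$ or $R_{\theta+\pi}\sigma$ is a separatrix; let $\varphi$ be its initial angle. The curves $\sigma$ which meet $U$ have total measure $N(\theta)+N(\theta+\pi)$. The map $(\varphi,s,y)\mapsto w$ locally carries $\di\varphi\,\di s\,\di y/2\pi$ to $\di m$. Finally, for each $\sigma$,
$$\iint_{y^2+h_\sigma(s)^2<r^2}h'_\sigma(s)\,\di s\,\di y\le\frac{\pi r^2}2 ,$$
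because $h_\sigma$ is non-negative and non-decreasing. Integrating over $\varphi$ proves the lemma.
\end{proof}

\begin{proposition}\label{p-separatrices}
Almost every separatrix is dense in $M$.
\end{proposition}

\begin{proof}
Let $\bar N$ and $\bar V(r)$ be the averages of $N(\theta)$ and $V_\theta(r)$ over $\theta$, so that $\bar V(r)\le\bar Nr^2/2+Cr^{9/4}$. For large $K$ let $\Psi(r)$ equal $1$ for $r\le e^{-K}$, $K^{-1}\log(1/r)$ for $e^{-K}\le r\le1$, and $0$ for $r\ge1$. Apply Lemma \ref{l-energy} to $F_\theta=\Psi(d_\theta)$. By (\ref{e-eikonal}) the integrand on its right hand side vanishes where $\lambda=0$. Elsewhere we use $2xy\le\lambda^{-1}x^2+\lambda y^2$ and (\ref{e-eikonal}). This gives
\begin{equation}\label{e-upper}
\begin{aligned}
\int_M|\nabla\bar F|^2\,\di m&\le\frac1{K^2}\int_{(e^{-K},1)}\frac{\di\bar V(r)}{r^2}\\
&\le\frac1{K^2}\Big(\bar V(1)+2\int_{e^{-K}}^1\frac{\bar V(r)}{r^3}\,\di r\Big)\le\frac{\bar N}K+O(K^{-2}).
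\end{aligned}
\end{equation}
We also have $\int\lambda\bar F\,\di m=K^{-1}\int_{e^{-K}}^1\bar V(r)r^{-1}\di r=O(K^{-1})$.

Let $F$ be a weak limit of $\bar F$ in $L^2(M)$ as $K\to\infty$. By (\ref{e-upper}), $\nabla F=0$. So $F$ is locally a function of $\omega$ alone, and is invariant under the holonomy. The holonomy contains an irrational rotation, hence $F$ is constant. Since $\int\lambda F\,\di m=0$, we get $F=0$. As $\bar F\ge0$, it follows that $\bar F\to0$ in $L^1(M)$.

On the other hand $\bar F=1$ over the $e^{-K}$-neighborhood of $\Sigma$. Choose $r_0$ so that the $2r_0$-neighborhoods of the cone points are disjoint cones. On a radial segment, lifted to a leaf, the Cauchy--Schwarz inequality gives
$$(1-\bar F(r))^2\le(K+\log2r_0)\int_0^{2r_0}|\partial_s\bar F|^2s\,\di s,\qquad r_0\le r\le2r_0 .$$
Average over $r$ and $\omega$, and integrate over the polar angles at all cone points. We obtain
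$$\Theta-o(1)\le(K+\log 2r_0)\int_M|\nabla\bar F|^2\,\di m .$$
Together with (\ref{e-upper}) this shows that $\bar N\ge\Theta$. Since $N\le\Theta$, we have $N(\theta)=\Theta$ for almost every $\theta$.

Every non-empty open set $W\subset M$ contains $R_\theta U$ for some ball $U$ and all small $\theta$. So almost every separatrix meets $W$. Now let $W$ run through a countable base.
\end{proof}

A closed invariant set with an interior point contains a dense separatrix. Therefore:

\begin{corollary}\label{c-interior}
A closed subset of $M$ which is a union of maximal geodesics and has non-empty interior equals $M$.
\end{corollary}

\section{Two Irrational Corners}\label{s-bipolar}

The double of $P$ is the flat sphere made of two copies of $P$ glued along the boundary. Its cone angles are $2\alpha_i$, and billiard orbits lift to its geodesics.

\begin{definition}
A flat sphere is {\em bipolar} if exactly two of its cone angles are not in $\pi\bbz$. An irrational polygon is {\em bipolar} if its double has a branched covering onto a bipolar sphere which is a local isometry off a finite set.
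\end{definition}

Throughout the section $P$ is bipolar, $S'$ is its double, and $S'\to S$ is the covering. Let $A,B$ be the two special points of $S$. We include in $\Sigma$ the branch values and the images of the corners. A cone angle of $S'$ is an integer multiple of the angle at its image, and $\vartheta_A+\vartheta_B\in\pi\bbz$ by the Gauss--Bonnet formula. So both $\vartheta_A$ and $\vartheta_B$ are irrational multiples of $\pi$, and all preimages of $A,B$ are corners.

Let $\hat S$ be the universal cover of the annulus $S\setminus\{A,B\}$. We identify it with $\bbr\times(0,1)$ so that the deck group is generated by $\tau(a,b)=(a+1,b)$, the points $A$ and $B$ correspond to $b=0$ and $b=1$, and short radial segments at $A$ and $B$ are vertical. The surface $\hat S$ is simply connected and its cone angles lie in $\pi\bbz$. Its holonomy is therefore contained in $\{\pm1\}$. Hence every tangent line at a regular point of $\hat S$ has a {\em slope} in $\bbr/\pi\bbz$, which is invariant under parallel transport. With a suitable choice of sign, $\tau$ adds $\vartheta_A$ to all slopes.

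\begin{lemma}\label{l-unbounded}
An orbit $u$ in $P$ gives rise to a path $\hat u$ in $\hat S$ of constant slope. If $u$ has infinitely many directions, then the coordinate $a$ is unbounded along $\hat u$.
\end{lemma}

\begin{proof}
Lift $u$ to $S'$, project it to $S$, and lift it to $\hat S$. This is possible because $u$ avoids the corners. Near any point of $S'$ other than a corner, the slope pulls back to the usual angle of a line, up to an additive constant. So the slope of $\hat u$ is constant, even if $\hat u$ passes through points over $\Sigma\setminus\{A,B\}$.

Each of the two copies of $P$ in $S'$, with its corners removed, is simply connected. It thus has a lift to $\hat S$, on which $a$ is bounded. Each link of $u$ is mapped to $\hat S$ by one of these two lifts followed by a power of $\tau$. Links which use the same lift and the same power are parallel in $P$, because they have the same slope. If $a$ is bounded along $\hat u$, only finitely many powers occur, so $u$ has finitely many directions.
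\end{proof}

The next lemma constructs the barrier.

\begin{lemma}\label{l-barrier}
Let $I\subset\hat S$ be an open straight segment whose closure contains no cone point, and let $J$ be an open interval of slopes transverse to $I$. There are a non-empty open interval $J_0\subset J$ and $L>0$ with the following property. For each $\eta\in J_0$ there is a path $\beta_\eta$ from $b=0$ to $b=1$, contained in $\{|a|<L\}$, which consists of
\begin{itemize}
\item a straight segment of slope $\eta$ from $A$ to a point of $I$,
\item a subsegment of $I$,
\item a straight segment of slope $\eta$ from a point of $I$ to $B$.
\end{itemize}
It meets no cone point apart from its two ends.
\end{lemma}

\begin{proof}
Let $J_A$ be the set of $\eta\in J$ such that some lift of a separatrix from $A$ crosses $I$ with slope $\eta$. It is dense in $J$, since by Proposition \ref{p-separatrices} some separatrix from $A$ is dense in $M$. It is open, since the segment from $A$ to $I$ can be rotated slightly about $A$. The same holds for the analogous set $J_B$. Take $\eta_0\in J_A\cap J_B$ and two segments of slope $\eta_0$ joining $A$ and $B$ to $I$. Rotating them slightly about $A$ and $B$ gives the paths $\beta_\eta$ for all $\eta$ near $\eta_0$.
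\end{proof}

\begin{theorem}\label{t-bipolar}
Every bipolar polygon is quasi-minimal.
\end{theorem}

\begin{proof}
Let $u$ be an orbit with infinitely many directions, and let $\xi$ be the slope of $\hat u$. We first show that $u$ meets every non-empty open set $W$ in the bundle $M/\pm$ of tangent lines of $S\setminus\Sigma$. Choose $I$ and $J$ as in Lemma \ref{l-barrier} so that all lines based on $I$ with slope in $J$ project into $W$.

By Lemma \ref{l-unbounded} we may assume that $a$ is unbounded above along $\hat u$; the other case is symmetric. Since $\vartheta_A\notin\pi\bbq$, there is an integer $n>L+a(\hat u(0))$ with $\eta:=\xi-n\vartheta_A\in J_0$. The path $\tau^n\beta_\eta$ crosses the band $\{|a-n|<L\}$ from bottom to top, while $\hat u$ crosses it from left to right. So the two paths meet.

The first and last segments of $\tau^n\beta_\eta$ have slope $\xi$. If $\hat u$ met one of them, it would follow it, forward or backward in time, all the way to $A$ or $B$. This is impossible, because $\hat u$ starts outside the band and $u$ never hits a corner. Hence $\hat u$ meets $\tau^nI$. Applying $\tau^{-n}$, we get a line of slope $\eta\in J$ based on $I$. Thus $u$ meets $W$. The same is true of every tail of $u$.

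Let $M'$ be the unit tangent bundle of $S'$ with the preimage of $\Sigma$ removed. Let $\Omega\subset M'$ be the $\omega$-limit set of the lift of $u$. It is closed and is a union of maximal geodesics. The map $M'\to M/\pm$ is a finite covering, so by what we have just proved it maps $\Omega$ onto $M/\pm$. Cover $M'$ by countably many compact sets, each contained in an open set on which this map is injective. Baire's theorem then shows that $\Omega$ has an interior point. By Corollary \ref{c-interior}, applied to $S'$, we have $\Omega=M'$. Hence $u$ is dense in $P\times S^1$.
\end{proof}

\begin{corollary}\label{c-examples}
An irrational polygon is quasi-minimal in each of the following cases:
\begin{enumerate}
\item all but two of its angles are multiples of $\pi/2$, as in a right triangle or a right trapezoid;
\item it is an isosceles triangle or an isosceles trapezoid;
\item it is a parallelogram.
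\end{enumerate}
\end{corollary}

\begin{proof}
In case (1) the double is itself a bipolar sphere. In case (2) divide the double by the mirror symmetry of $P$ composed with the exchange of the two copies. In case (3) divide it by the central symmetry of both copies. Let $\alpha$ be a base angle of $P$. The quotient is a sphere with cone angles $2\alpha,\pi-2\alpha,\pi$ for the triangle, and $2\alpha,2\pi-2\alpha,\pi,\pi$ for the two quadrilaterals.
\end{proof}

\section{Typical Angles}\label{s-typical}

In this section directions are written as angles. Let $\mathcal P_k$ be the space of $k$-gons with $p_1=0$ and $p_2=1$. It is an open subset of $\mathbb C^{k-2}$. The angles of $P\in\mathcal P_k$ are determined by the vector $\alpha=\alpha(P)=(\alpha_2,\dots,\alpha_k)\in\bbr^{k-1}$.

The side $e_i$ has direction $\gamma_i=\sum_{j=2}^i(\pi-\alpha_j)$, and reflection in it sends $\xi$ to $2\gamma_i-\xi$. So the direction of an orbit after $n$ reflections satisfies
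\begin{equation}\label{e-cocycle}
(-1)^n\xi_n=\xi_0+\langle m_n,\alpha\rangle\pmod{2\pi}.
\end{equation}
Here the vectors $m_n\in2\bbz^{k-1}$ depend only on the code, $m_0=0$, and the entries of $m_n-m_{n-1}$ lie in $\{0,\pm2\}$. If $(m_n)$ is bounded, the orbit has finitely many directions. We call an orbit {\em $\varepsilon$-sparse} if it misses an open $\varepsilon$-ball centered at a point of $P\times S^1$.

\begin{lemma}\label{l-drift}
Let $\mathcal K\subset\mathcal P_k$ be compact, $\varepsilon>0$ and $\beta\in\pi\bbq^{k-1}$. There is $\delta=\delta(\mathcal K,\varepsilon,\beta)>0$ such that if $P\in\mathcal K$ and $|\alpha(P)-\beta|<\delta$, then every $\varepsilon$-sparse orbit in $P$ satisfies
$$|\langle m_n,\alpha(P)-\beta\rangle|\le2\pi\quad\text{for all }n.$$
\end{lemma}

\begin{proof}
Otherwise there are polygons $P_j\to P_0$ in $\mathcal K$, with $\alpha(P_0)=\beta$, and $\varepsilon$-sparse orbits $u_j$ in $P_j$ which violate the inequality. We may assume that the centers of the missed balls converge to $(x^*,\xi^*)$. Let $D_0$ be the finite group of the rational polygon $P_0$. Choose a direction $\theta$ which is non-exceptional for $P_0$, with $|\theta-\xi^*|<\varepsilon/2$.

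Along $u_j$ put $\theta_n=\xi_0+\langle m_n,\alpha(P_j)-\beta\rangle$. The group $D_0$ contains the reflection $\xi\mapsto-\xi$ and the rotations by $\langle m_n,\beta\rangle$. So (\ref{e-cocycle}) gives $\xi_n\in D_0\theta_n$. The real numbers $\theta_n$ move over an interval longer than $2\pi$, in steps whose size tends to zero as $j\to\infty$. Hence we can choose $n_j$ with $\theta_{n_j}\to\theta$ modulo $2\pi$. Restart $u_j$ at its $n_j$th reflection. Then on each bounded time interval the directions of $u_j$ approach the set $D_0\theta$ uniformly.

By the Arzel\`a--Ascoli theorem, a subsequence of the $u_j$ converges, uniformly on bounded time intervals, to a curve $c$ in $P_0$. On every time interval on which it avoids the corners, $c$ is a billiard trajectory with directions in $D_0\theta$. For small $r$, a trajectory leaves the $r$-neighborhood of a corner within time $2r$, so $c$ does not rest at a corner. If $c$ were at a corner at two different times, it would contain a generalized diagonal, contrary to the choice of $\theta$. So a tail of $c$ is an orbit. By Theorem \ref{t-zk} it is dense in $P_0\times D_0\theta$. In particular it enters the $\varepsilon$-ball around $(x^*,\xi^*)$ at a point over $P_0^\circ$. Then for large $j$ the orbit $u_j$ enters the ball it was supposed to miss, a contradiction.
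\end{proof}

\begin{theorem}\label{t-typical}
For every $k\ge3$ there is a dense $G_\delta$ set $\mathcal G_k\subset\bbr^{k-1}$ such that every $k$-gon $P$ with $\alpha(P)\in\mathcal G_k$ is quasi-minimal.
\end{theorem}

\begin{proof}
Fix $\mathcal K$ and $\varepsilon$. For $\beta\in\pi\bbq^{k-1}$ let $O(\beta)$ be the open ball with center $\beta$ and radius $\delta(\mathcal K,\varepsilon,\beta)$. Let $\mathcal G(\mathcal K,\varepsilon)$ be the set of $\alpha$ for which there are $\beta^1,\dots,\beta^{k-1}\in\pi\bbq^{k-1}$ such that $\alpha\in\bigcap_iO(\beta^i)$ and the vectors $\alpha-\beta^i$ are linearly independent. This set is open.

It is also dense. Given a non-empty open set $O_0$, choose successively $\beta^i\in O_{i-1}\cap\pi\bbq^{k-1}$ outside the affine span of $\beta^1,\dots,\beta^{i-1}$, and put $O_i=O_{i-1}\cap O(\beta^i)$. Every $\alpha\in O_{k-1}$ outside the hyperplane through $\beta^1,\dots,\beta^{k-1}$ belongs to $\mathcal G(\mathcal K,\varepsilon)$.

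If $P\in\mathcal K$ and $\alpha(P)\in\mathcal G(\mathcal K,\varepsilon)$, then Lemma \ref{l-drift} bounds $k-1$ independent linear forms of $m_n$ along any $\varepsilon$-sparse orbit. So $(m_n)$ is bounded, and the orbit has finitely many directions. Exhaust $\mathcal P_k$ by an increasing sequence of compact sets $\mathcal K_j$, and put
$$\mathcal G_k=\bigcap_j\mathcal G(\mathcal K_j,1/j)\setminus\pi\bbq^{k-1}.$$
An orbit which is not dense is $1/j$-sparse for all large $j$, and the theorem follows.
\end{proof}

Theorems \ref{t-bipolar}, \ref{t-typical} and \ref{t-bt} give the classification of orbit closures.

\begin{corollary}\label{c-closures}
Let $P$ be bipolar, or let $\alpha(P)\in\mathcal G_k$. Then the closure of every orbit is a periodic orbit, a flat strip or $P\times S^1$. Every non-exceptional orbit is dense in $P\times S^1$.
\end{corollary}

\section{Coding by Sides}\label{s-coding}

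Throughout the section $P$ is an irrational $k$-gon, $u$ is an orbit which is dense in $P\times S^1$, and $v$ is an orbit with the same code in a $k$-gon $Q$. The corners and sides of $Q$ are $q_i$ and $f_i$, and its linear reflections are $r_i'$. The inward unit normals of $e_i$ and $f_i$ are $n_i$ and $n_i'$. Directions are now unit complex numbers, and $G$ is the set of directions which are non-exceptional for $P$.

Since $u$ is dense, every finite word which occurs in a code of $P$ occurs in the code of $u$, and hence in $Q$. We know only this one inclusion, so the theorem of \cite{DELS} does not apply and we argue directly.

\begin{lemma}\label{l-cell}
Let $(\sigma_n)_{n\ge1}$ be a non-periodic sequence all of whose initial words occur in $Q$. Let $\Lambda_n$ be the closure of the set of oriented lines carrying a segment of a trajectory in $Q$ whose next $n$ reflections are in $f_{\sigma_1},\dots,f_{\sigma_n}$. Then $\bigcap_n\Lambda_n$ is a single line.
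\end{lemma}

\begin{proof}
The sets $\Lambda_n$ are compact, nested and non-empty. Unfold $Q$ along the sequence. A line of the intersection meets all the unfolded sides in order, and these go to infinity. So all such lines have the same direction. Suppose that there are two of them, and fix a parallel line $\Delta$ strictly between them. For each $n$ there are two trajectories with word $\sigma_1\dots\sigma_n$, close to the two lines, which stay on opposite sides of $\Delta$ up to the $n$th reflection. Since $Q$ is simply connected, the quadrilaterals between their corresponding links lie in $Q$. So $\Delta$ also carries a trajectory with this word. Thus every such $\Delta$ gives an orbit with code $(\sigma_n)$, which contradicts Theorem \ref{t-gkt}.
\end{proof}

Let $(x,\xi)\in P^\circ\times G$. At least one of its forward and backward trajectories is infinite, and has a non-periodic code by Theorem \ref{t-gkt}. Take points of $u$ which tend to $(x,\xi)$, at times tending to infinity, and consider the lines carrying the corresponding links of $v$. By Lemma \ref{l-cell}, applied forward or backward, they converge to an oriented line $\Phi(x,\xi)$ which does not depend on the choices. Nearby points share a long forward or backward word with $(x,\xi)$, so the same lemma shows that $\Phi$ is continuous on $P^\circ\times G$. It is constant along segments of direction $\xi$ in $P^\circ$. Two further properties pass to the limit from $v$.
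\begin{itemize}
\item[(A)] If the link through $(x,\xi)$ begins inside $e_i$, then $\Phi(x,\xi)$ meets $f_i$, and its direction has a non-negative scalar product with $n'_i$.
\item[(B)] The lines assigned to the links before and after a reflection in $e_i$ are mirror images of each other in the line of $f_i$.
\end{itemize}

\begin{lemma}\label{l-parallel}
The direction $g(\xi)$ of $\Phi(x,\xi)$ does not depend on $x$. When $x$ moves to the left of $\xi$, the line $\Phi(x,\xi)$ moves weakly to the left.
\end{lemma}

\begin{proof}
As $P^\circ$ is connected, it suffices to consider a short segment $I\subset P^\circ$ perpendicular to $\xi$. Order $I$ from right to left. In suitable positively oriented coordinates $(z,y)$, the line $\Phi(x,\xi)$, $x\in I$, is the graph of $y(x)+\kappa(x)z$, directed towards increasing $z$. The functions $y$ and $\kappa$ are continuous.

All but countably many $x\in I$ have a bi-infinite trajectory. Let $x<\tilde x$ be two such points, close to each other. By Theorem \ref{t-gkt} their codes separate both in the future and in the past. Glue copies of $P$ along the maximal common word, including the first and last copies, in which the separations take place. The result is a topological disc. The two trajectories give disjoint crosscuts of it, whose ends lie on four different boundary sides. The same is true of any two pieces of $u$ which approximate them well enough.

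Build the analogous disc from $Q$. Its boundary sides come in the same cyclic order. The corresponding pieces of $v$ are straight crosscuts, so they meet at most once, and transversally. Their ends are not linked. Therefore they are disjoint, and they have the same left-right order as in $P$. So the second piece is to the left of the first at both the first and the last common side.

Fix $x$ and $z\in\bbr$. If $\tilde x$ is close enough to $x$, these two sides lie far away in the unfolding, one ahead and one behind. Passing to the limit, we get
$$y(\tilde x)+\kappa(\tilde x)z\ge y(x)+\kappa(x)z .$$
By continuity this holds for all $\tilde x>x$ close to $x$. Thus the continuous function $y+\kappa z$ has non-negative right derived numbers off a countable set, and so it is non-decreasing on $I$. Since $z$ is arbitrary, $\kappa$ is constant and $y$ is non-decreasing.
\end{proof}

\begin{lemma}\label{l-angles}
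After a rotation of $Q$ we have $g(\xi)=\xi$ on $G$, and $n_i'=n_i$ for all $i$.
\end{lemma}

\begin{proof}
The function $g$ is continuous on $G$, and $g(r_i\xi)=r_i'g(\xi)$ by (B). Some $r_{i-1}r_i$ is an irrational rotation, and $g$ is an eigenfunction of it. Hence $g(\xi)=c\xi^j$ for some $j\in\bbz$ and $|c|=1$. By (A), $g$ maps the open half circle centered at $n_i$ into the closed half circle centered at $n_i'$. This excludes $|j|\ge2$. It also excludes $j=0$, because the $n_i'$ span the plane and $\sum|f_i|n_i'=0$. So $g$ is an isometry of the circle, and $g(n_i)=n_i'$. In both polygons the angles from one normal to the next, taken in $(-\pi,\pi)$, add up to $2\pi$. Hence $j=1$.
\end{proof}

\begin{proposition}\label{p-similar}
There is an orientation preserving similarity which maps each $p_i$ to $q_i$. It maps $u$ to $v$ from the first reflection on.
\end{proposition}

\begin{proof}
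Normalize $Q$ as in Lemma \ref{l-angles}. For $\xi\in G$ and $x\in P^\circ$ put $H_\xi(x)=\xi\wedge q$, where $q$ is any point of $\Phi(x,\xi)$ and $\wedge$ is the determinant. By Lemma \ref{l-parallel}, $H_\xi$ is locally a continuous non-decreasing function of $\xi\wedge x$. It extends continuously to $P$. This is clear at the open sides. A neighborhood of a corner is cut by the line of direction $\xi$ into at most three convex sectors. On each of them $H_\xi$ is a bounded monotone function of $\xi\wedge x$, so it has a limit at the corner. The limits from adjacent sectors agree, by continuity across their common ray.

Put $o_i(\xi)=H_\xi(p_i)-\xi\wedge q_i$. We claim that $o_i=0$. Suppose first that $\xi$ has positive scalar product with both $n_{i-1}$ and $n_i$. Then the intervals $\xi\wedge f_{i-1}$ and $\xi\wedge f_i$ have only the point $\xi\wedge q_i$ in common. By (A) both contain $H_\xi(p_i)$, so $o_i(\xi)=0$. These $\xi$ fill an arc bounded by the axes of $r_{i-1}$ and $r_i$. Its images under the group generated by these two reflections cover $G$. Applying (B) to reflection points which tend to $p_i$, we get
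$$o_i(r_{i-1}\xi)=o_i(r_i\xi)=-o_i(\xi).$$
This proves the claim.

Let $[p_i,p_j]$ be an interior diagonal of $P$. Since $H_\xi$ is monotone along it,
$$\xi\wedge(p_j-p_i)>0\ \Longrightarrow\ \xi\wedge(q_j-q_i)\ge0\qquad(\xi\in G).$$
As $G$ is dense, $q_j-q_i$ is a non-negative multiple of $p_j-p_i$. For the sides of $P$ the multiple is positive, by Lemma \ref{l-angles}. Triangulate $P$ by diagonals. In each triangle the three multiples are equal, because the edge vectors add up to zero and any two of them are independent. Hence all the multiples are equal, and $Q$ is a translate of a positive multiple of $P$. The image of $u$ has the same non-periodic code as $v$, so the last assertion follows from Theorem \ref{t-gkt}.
\end{proof}

\section{Code Equivalence - Main Results}\label{s-main}

Theorems \ref{t-bipolar} and \ref{t-typical} verify the density hypothesis of Section \ref{s-coding} for every orbit with infinitely many directions. With Theorem \ref{t-bt} and Proposition \ref{p-similar} we obtain

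\begin{theorem}\label{t-code}
Let $P$ be a $k$-gon which is bipolar or satisfies $\alpha(P)\in\mathcal G_k$. Let $u$ be any orbit in $P$ with infinitely many directions, for example any non-exceptional orbit. If a $k$-gon $Q$ has an orbit $v$ with the same code as $u$, then $Q$ is similar to $P$. The similarity respects the numbering of the sides and maps $u$ to $v$ from the first reflection on.
\end{theorem}

In particular, each non-exceptional orbit in an irrational right triangle, isosceles triangle or parallelogram determines its table. Unlike in the rational case \cite{BT2}, no unique ergodicity is needed to recover the side lengths.

Following \cite{BT1,BT2}, consider two orbits $u$ in $P$ and $v$ in $Q$ whose reflection points are dense in $\partial P$ and $\partial Q$. The polygons are {\em code equivalent} with leaders $u,v$ if the two codes agree. They are {\em order equivalent} with leaders $u,v$ if the two sequences of reflection points have the same cyclic order. Code equivalent polygons have the same number of sides, and an orientation preserving similarity preserves the cyclic order. Thus Theorem \ref{t-code} implies

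\begin{corollary}\label{c-order}
Let $P$ be bipolar, or let $\alpha(P)\in\mathcal G_k$. If $P,Q$ are code equivalent with leaders $u,v$ and $u$ is non-exceptional, then $P,Q$ are similar, and they are order equivalent with leaders $u,v$.
\end{corollary}

\end{document}
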